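\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{q}{}
\numberwithin{equation}{section}

\newcommand{\tsp}{\mathrm{TSP}}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}

\begin{document}

\title[Hardness of the random Euclidean TSP]{Hardness of the random Euclidean TSP for densities bounded above and below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Several families of algorithms are known to be unable to find the shortest tour through $n$ random points efficiently. We prove a lower bound against all algorithms. For every $d\geq 3$ there is a fixed density on $[0,1]^d$, which takes two positive values and is constant outside a set of arbitrarily small volume, with the following property. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial time algorithm, given $n$ independent points from this density, finds an optimal tour with probability bounded away from zero. Under the Exponential Time Hypothesis, none even achieves relative error $(\log n)^{-C}$, so the logarithmic error of Karp's partitioning algorithm can be improved only in its exponent. The proof stores truth values in the ordered phase of a disordered spin system built out of the tour. The uniform density and the planar case remain open.
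\end{abstract}

\maketitle

\section{Introduction}
Let $\cX_n$ consist of $n$ independent points with density $f$ on $[0,1]^d$. By the theorem of Beardwood, Halton and Hammersley \cite{BHH}, the length of the shortest tour through $\cX_n$ satisfies
\[
\tsp(\cX_n)\sim\beta_d\,n^{\frac{d-1}{d}}\int f^{\frac{d-1}{d}}\qquad a.s.
\]
Our understanding of this length continues to improve: see \cite{DC} for recent bounds on $\beta_2$, and \cite{Su} for a central limit theorem in the plane. Much less is known about the difficulty of finding the tour. The problem is NP-hard in the worst case \cite{GGJ,Pap}, and the question is whether randomness makes it easy.

On the positive side, Karp's partitioning algorithm \cite{Karp,HT} runs in polynomial time, and its relative error on random points is a negative power of $\log n$. The negative results concern particular kinds of algorithm. Frieze and Pegden \cite{FP} separated $\beta_d$ from the corresponding constants for 2-factors and for the Held--Karp relaxation. They deduced that branch and bound with either of these lower bounds needs time $e^{\Omega(n/\log^6n)}$ on uniform points. Pegden and Sevekari \cite{PS} extended the separation to comb inequalities of bounded size. In \cite{FP2} it is shown that no polynomial time heuristic from a class called scalefree attains $\beta_d$, unless $\mathrm P=\mathrm{NP}$.

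These proofs look in the sample for copies of a prescribed bad configuration. Such a configuration can be expected to appear only if it has $O(\log n)$ points, and then dynamic programming solves it in polynomial time. So this method does not reach general algorithms.

If $f$ is allowed to vanish, or to have polynomially high peaks, one can instead draw a worst-case instance into $f$ and let the sample reproduce it. Hardness results in smoothed analysis rest on the same principle, namely that the noise is polynomially small \cite{BV}. We work under the usual regularity assumption, which rules this out. Let $\cF_M$ be the set of densities on $[0,1]^d$ with
\[
\sup f\leq M\inf f,
\]
where $M$ is a constant. Whatever pattern is drawn into such a density, the sample misses a constant fraction of it and scatters stray points through all of it. The effect of these errors on the tour length is proportional to the volume of the pattern, and far exceeds the gap in any of the standard reductions.

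We show that the problem is hard nonetheless. Say that an algorithm is \emph{$(\gamma,p)$-accurate} on a family of densities if, for all $n\geq n_0$ and all $f$ in the family, it returns with probability at least $p$ a tour of $\cX_n$ of length at most $(1+\gamma(n))\tsp(\cX_n)$. Algorithms may be randomized, and may read as many binary digits of the coordinates as their running time permits.

\begin{theorem}\label{t.class}
For every $d\geq3$ there are constants $M$ and $C_0$ such that the following hold for all $a,p>0$.
\begin{enumerate}[(a)]
\item If a polynomial time algorithm is $(n^{-a},p)$-accurate on $\cF_M$, then $\mathrm{NP}\subseteq\mathrm{BPP}$.
\item If a polynomial time algorithm is $((\log n)^{-C_0},p)$-accurate on $\cF_M$, or an algorithm running in time $\exp(n^{1/C_0})$ is $(0,p)$-accurate on $\cF_M$, then 3SAT on $h$ variables has a randomized algorithm running in time $2^{O(\sqrt h)}$.
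\end{enumerate}
\end{theorem}

The conclusion of (b) contradicts the randomized form of the Exponential Time Hypothesis (ETH) \cite{IP}. Both bounds in (b) are best possible apart from the value of $C_0$. Indeed, on arbitrary inputs, relative error $(\log n)^{-1/(d-1)}$ can be achieved in polynomial time \cite{KNW}, and an optimal tour can be found in time $\exp(O(n^{1-1/d}))$ \cite{BBKK}. In this sense random points from $\cF_M$ are no easier than worst-case points.

The hard densities in Theorem \ref{t.class} depend on $n$. They can be combined into a single density, as close to uniform in total variation as we please.

\begin{theorem}\label{t.fixed}
Let $d,M,C_0$ be as above, and let $\alpha>0$. There is a countable union of boxes $S\subseteq[0,1]^d$, of volume less than $\alpha$, such that the density $f$ proportional to $1+(M-1)\mathbf 1_S$ has the following properties.
\begin{enumerate}[(a)]
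\item If $\mathrm{NP}\not\subseteq\mathrm{BPP}$, then for every polynomial time algorithm and every $a>0$,
\[
\liminf_{n\to\infty}\Pr\bigl(\text{its tour has length at most }(1+n^{-a})\tsp(\cX_n)\bigr)=0.
\]
\item Under the randomized ETH, the same holds with $(\log n)^{-C_0}$ in place of $n^{-a}$. It also holds with $0$ in place of $n^{-a}$ for every algorithm running in time $\exp(n^{1/C_0})$.
\end{enumerate}
\end{theorem}

For this density, then, no choice of polynomial time lower bounds, cutting planes or branching rules makes branch and bound efficient, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. We know of no earlier hardness result against general algorithms for densities bounded above and below. We do not settle the case $M=1$ studied in \cite{FP}: our $M$ is a large constant. The proof also needs $d\geq3$ in an essential way.

The proof has three steps. In Section \ref{s.rules} we draw a graph whose Hamilton cycles obey any given system of local constraints on a lattice, using gadgets in the tradition of \cite{GGJ,Pap}. In Section \ref{s.repair} we replace its vertices by random clusters, add stray points, and bound the cost of repairing a tour in a given region. In Section \ref{s.gap} we store each truth value in a thick rod of spins that are constrained to agree. The errors in the sample may favor one state of a rod over the other, by an amount proportional to its volume. We cancel this bias by a random relabeling of the spins, as in the Mattis model \cite{Mattis}. What is left behaves like a weak random field, which does not destroy order in three or more dimensions \cite{Imbrie}.

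Our treatment of this last point adapts two ideas from the random field Ising model. One is the method of Ding and Zhuang \cite{DZ}, who run a Peierls argument by flipping the disorder together with the spins. The other is the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS} and Chalker \cite{Chalker}. The PCP theorem then absorbs the errors at the places where rods interact.

\begin{remark}
The proof of Theorem \ref{t.class} uses only the lengths of the tours returned. With medians in place of minima in Section \ref{s.alg}, it applies equally to algorithms that merely estimate $\tsp(\cX_n)$, with success probability $2/3$. In particular it applies to every relaxation that can be solved in polynomial time.
\end{remark}

\section{Tours and local rules}\label{s.rules}
Fix $d\geq3$. The letters $C,c$ denote positive constants depending only on $d$, which may change from line to line. We begin with some standard facts.

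\begin{observation}\label{o.basic}\leavevmode
\begin{enumerate}[(a)]
\item A connected multigraph with even degrees, whose vertices include the points of $P$, has length at least $\tsp(P)$.
\item Any $k$ points in a $j$-dimensional cube of side $A$, where $2\leq j\leq d$, lie on a tour of length at most $CAk^{1-1/j}$.
\item If $P$ lies in a cube of side $A$ in $\mathbb R^d$ and $Q$ is a subcube, then
\[
|\tsp(P)-\tsp(P\cap Q)-\tsp(P\setminus Q)|\leq CA|P|^{\frac{d-2}{d-1}}.
\]
\item If $P$ is a Poisson process on a cube of volume $v\geq 1$, with intensity between two positive constants, then $\tsp(P)$ has variance $O(v)$.
\end{enumerate}
\end{observation}
\begin{proof}
For (a), shortcut an Euler tour. Part (b) is due to Few \cite{Few}.

For (c), the two partial tours can be joined at cost $CA$. Conversely, cut an optimal tour of $P$ at the at most $2|P|$ points where it crosses $\partial Q$. By (b), applied to each face, these points lie on a cycle of length at most $CA|P|^{(d-2)/(d-1)}$. Add this cycle to the pieces inside $Q$, double some of its edges to correct the parities, and use (a). Do the same outside $Q$.

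Part (d) follows from the Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP}. Adding a point $x$ changes $\tsp(P)$ by at most twice the distance from $x$ to $P$, and this distance has bounded second moment.
\end{proof}

Let $\La=\{1,\dots,L\}^d$ and $V=L^d$. We call the elements of $\La$ \emph{cells}. Distances between cells are measured in the $\ell_\infty$ norm, and two cells are \emph{adjacent} if they differ by a unit vector $e_i$. The \emph{forward neighbors} of $x$ are the cells $x+e_i$.

A \emph{spin configuration} assigns a sign $\tau(x,k)=\pm1$ to every cell $x$ and every \emph{layer} $k\in\{0,1,2,3\}$. A \emph{rule} at $x$ is a nonempty set of permitted values for the spins of $x$ and of its forward neighbors. A \emph{program} $R$ is a choice of a rule at every cell. We associate a graph $G(R)$ with each program, as follows.

\subsubsection*{Variables and clauses}
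The cell $x$ has one Boolean variable for each of its own four spins, and one for a copy of each spin of each forward neighbor. The rule at $x$ is written as a conjunction of clauses in these variables. Two further clauses say that a copy equals its original. Thus every clause involves either one cell or two adjacent cells.

\subsubsection*{Rings}
Each variable is represented by an even cycle, its \emph{ring}. The two perfect matchings of the ring stand for the two values of the variable. For each occurrence of the variable in a clause we mark one edge of the ring as a \emph{handle}, choosing it from the matching that makes this occurrence false. We take the ring long enough that its handles are disjoint and no edge joins two of them.

\subsubsection*{Clause cycles}
A \emph{wire} is a long path of new vertices. For each clause, we add wires that join its handles into a single cycle, the \emph{clause cycle}. All vertices not on clause cycles are called \emph{service vertices}.

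\subsubsection*{Service wires and switches}
We pair up the remaining vertices of each ring and join each pair by a wire. In each cell we add a closed wire, its \emph{bus}. For each two adjacent cells we add a closed wire that runs from one to the other and back. In each cell, we attach every one of these wires that meets the cell to the bus by a \emph{switch}: we choose an edge $uu'$ of the wire and an edge $vv'$ of the bus, and add the edges $uv$ and $u'v'$ to form a 4-cycle.

\medskip
Rings and switches are called \emph{junctions}. We arrange that they are disjoint, that each lies in one cell, and that the third edge at each junction vertex leads to a vertex of degree 2 in the same cell.

Consider a subgraph in which all the vertices of some cells have degree 2. In those cells it has the following properties.
\begin{enumerate}[(P1)]
\item It uses every edge that is not in a junction, and one of the two perfect matchings of each junction. In particular it gives a value to each variable.
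\item The cycle of a violated clause is a component of the subgraph. If a clause is satisfied, then every vertex of its cycle is connected to a service vertex in one of the cells of that clause. This is because some handle is unused, and its ends are then matched to service vertices.
\item Suppose the subgraph is a disjoint union of cycles. If the two used edges of a switch lie on different cycles, then replacing them by the other two edges merges those cycles. If no switch of a cell allows such a move, then all service vertices of that cell lie on one cycle.
\end{enumerate}

\begin{lemma}\label{l.draw}
There are constants $D,j_0,c_0>0$, depending only on $d$, for which the following holds. Identify the cells with the closed cubes of side $D$ that tile $[0,DL]^d$. For suitable lengths of the wires, the vertices of $G(R)$ can be placed at points, called \emph{sites}, in the interiors of their cells so that:
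\begin{enumerate}[(a)]
\item sites adjacent in $G(R)$ are at distance $1$, and all other pairs of sites are at distance at least $1+c_0$;
\item every cell has $j_0$ sites, and their arrangement depends only on the rule at that cell and on which of its faces lie on the boundary of $[0,DL]^d$;
\item the edges between two adjacent cells join vertices of degree $2$, in positions that do not depend on the program.
\end{enumerate}
\end{lemma}
\begin{proof}
There are only finitely many kinds of cell. For each kind, represent the junctions by distinct points of a unit cube and the wires by disjoint smooth curves, which is possible since $d\geq3$. Let the curves leave each junction along rays in the directions of the vertices of a regular polygon. Let them meet the faces at right angles, in positions independent of the rule, and let each contain a straight stretch.

Dilate by a large integer $D$. Replace each junction by a regular polygon with unit sides whose vertices lie on the rays. Inscribe in each curve a path with unit edges, so that the edges between cells are bisected by the faces. A slight bow in the straight stretch lets the path end at the required point. The dilated curves have small curvature, and they are far apart except where rays diverge from a polygon. Hence nonadjacent sites are at distance greater than 1.

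Each cell now has $O(D)$ sites. By letting the bus meander in an unused subcube of side $cD$, we can add any number of sites up to $cD^2$, and so make the numbers equal. The constant $c_0$ exists because there are finitely many arrangements.
\end{proof}

\section{Repairing a random tour}\label{s.repair}
We now introduce rational parameters $\mu$ (large) and $\delta,\e$ (small). Around each site we place a \emph{pocket}, which is a cube of side $\delta/d$ with rational corners containing the site. We take $\delta\leq c_0/4$, and small enough that the pockets are disjoint and lie inside their cells.

Each pocket receives a \emph{cluster}, consisting of a Poisson number of uniform points with mean $\mu$. We add an independent Poisson process of intensity $\e$ on $[0,DL]^d$, whose points are called \emph{stray}. The union $P(R)$ of all these points is a Poisson process, of intensity $\e M$ in the pockets and $\e$ elsewhere, where
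\[
M=1+\frac{\mu}{\e(\delta/d)^d}.
\]

We construct $P(R)$ for all programs at once. The stray points are the same for all programs, and the $j$th cluster of each cell is simply translated to the $j$th pocket of that cell. The \emph{noise} in the cell $x$ is
\[
\xi_x=\delta\bigl(1+\#\{\text{cluster points}\}\bigr)+\#\{\text{empty clusters}\}+\#\{\text{stray points}\},
\]
all counted in $x$. The variables $\xi_x$ are independent and identically distributed, and do not depend on the program. Given any $t\geq1$, by choosing $\mu$ large and then $\delta$ and $\e$ small we can ensure that
\begin{equation}\label{e.noise}
\E e^{t\xi_x}\leq2.
\end{equation}
The constants $C,c$ never depend on $t,\mu,\delta$ or $\e$.

\begin{observation}\label{o.move}
Changing the rule at one cell $x$ changes $\tsp(P(R))$ by at most $C(1+\xi_x)$.
\end{observation}
\begin{proof}
For each nonempty cluster of $x$, make a detour from one of its old points through all of its new points, and then shortcut the old points. The detour costs at most $C$, plus $2\delta$ per point.
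\end{proof}

Let $T$ be a tour of $P(R)$. An edge of $T$ is \emph{short} if its ends are in the same cluster, \emph{regular} if it joins the clusters of two adjacent sites, and \emph{irregular} otherwise. A cell is \emph{clean} if it contains no stray point, no irregular edge meets it, and each of its clusters is incident with exactly two regular edges, leading to different clusters. Otherwise it is \emph{dirty}.

By (P1), the tour determines the spins $\tau(x,\cdot)$ of each clean cell $x$. A tour contains no smaller cycle, so by (P2) every clause whose cells are clean is satisfied. Therefore:
\begin{equation}\label{e.obey}
\text{if $x$ and its forward neighbors are clean, then $\tau$ obeys the rule at $x$.}
\end{equation}

For $K\subseteq\La$, let $K^+$ be the set of cells within distance 1 of $K$. Call a cell \emph{marginal} if it is within distance 2 of both $K$ and $\La\setminus K$, and call the other cells of $K$ \emph{deep}. The next lemma says that rebuilding the tour in $K$ gains a constant for each dirty cell, and loses only the noise.

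\begin{lemma}\label{l.repair}
Let $T$ be a tour of $P(R)$, of length $|T|$, for which all marginal cells of $K$ are clean. Let $R'$ agree with $R$ except at deep cells. Suppose that the spins of the deep cells can be chosen so that, together with the spins of the marginal cells, they obey the rules of $R'$ throughout $K$. If $K$ contains $\Delta$ dirty cells, then
\[
\tsp(P(R'))\leq|T|-c_1\Delta+C\sum_{x\in K^+}\xi_x,
\]
where $c_1>0$ depends only on $d$.
\end{lemma}
\begin{proof}
No irregular edge meets a marginal cell. So every irregular edge that meets $K$ lies within one component of $K$ (under adjacency). The edges of $T$ with exactly one end in $K$ are the edges of Lemma \ref{l.draw}(c) on the boundary of $K$, each used once. Let $|T|_K$ be the total length of the edges of $T$ with an end in $K$, where these boundary edges have weight $\frac12$.

\emph{The old cost.} We claim that
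\begin{equation}\label{e.old}
|T|_K\geq j_0|K|+c_1\Delta-C\sum_{x\in K}\xi_x.
\end{equation}
Define the degree of a cluster as the number of edges of $T$ that leave it. Degrees are even, and they are positive for nonempty clusters. So the weighted number of edges in $K$ that are not short is at least
\[
j_0|K|-\#\{\text{empty clusters}\}+\#\{\text{clusters of degree}\geq4\}.
\]
We compare the length of each such edge with 1.
\begin{itemize}
\item A regular edge has length at least $1-2\delta$, and there are at most two of these for each cluster point.
\item An irregular edge between two clusters has length at least $1+c_0/2$. If it meets $j$ cells, its length is therefore at least $1+cj$.
\item An edge at a stray point that meets $j$ cells has length at least $1+cj-C$, and there are two of these for each stray point.
\end{itemize}
Now consider a dirty cell $x\in K$, which is necessarily deep. Either $\xi_x\geq1$, or an irregular edge meets $x$, or there is a cluster of degree at least 4 in $x$ or an adjacent cell. (If both edges from a cluster lead to the same cluster, then the latter has degree at least 4.) Summing these contributions gives \eqref{e.old}.

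\emph{The new tour.} Contract each cluster in $K^+\setminus K$ to its site. Delete all points in $K$ with their edges, and insert the sites of $G(R')$ in $K$. Use all their edges outside junctions. Set the rings according to the new spins, and set the switches arbitrarily. The result is a disjoint union of cycles. Every clause that involves a cell of $K$ is satisfied, because the marginal cells have kept their spins.

Apply the moves of (P3) in the cells of $K^+$ until none is available. These moves do not change the length. Afterwards, the service vertices of any cell of $K^+$ lie on one cycle. This cycle is the same for adjacent cells of $K^+$, since they share a service wire. By (P2), all the sites in a component of $K$ also lie on one cycle.

We check that only one cycle remains. Associate with each old point in $K$ the cycle of its component of $K$. Associate with each old point outside $K$ the cycle that now contains it or its site. The two ends of any edge of $T$ receive the same cycle. Indeed, such an edge lies within a component of $K$, or has been contracted or retained, or belongs to a switch in $K^+$. As $T$ is connected and every cycle is associated with some old point, there is just one cycle.

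This cycle has length $j_0|K|$ in $K$, counting boundary edges with weight $\frac12$. It remains to visit the cluster points in $K^+$ by detours from their sites, and the stray points in $K$ by detours from sites in their cells. These detours and the earlier contractions cost at most $C\sum_{x\in K^+}\xi_x$. Observation \ref{o.basic}(a) and \eqref{e.old} complete the proof.
\end{proof}

\section{Separating tour lengths}\label{s.gap}
We use the PCP theorem \cite{ALMSS} in the form given by Feige \cite{Feige}. There is an absolute constant $\theta>0$ and a polynomial time reduction from 3SAT to the following problem. We are given a formula $\phi$ with $N$ clauses, each on three distinct variables, in which each variable occurs at most five times. We must distinguish the case that $\phi$ is satisfiable from the case that $\phi$ is \emph{far}, meaning that every assignment violates at least $\theta N$ clauses. The number of variables is at most $N$, and by adding unused ones we make it exactly $N$.

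Let $w$ be the power of 2 with $N^8\leq w<2N^8$, and put $\ell=Nw$. Let $L\geq\ell^d$ be any multiple of $\ell$. All asymptotics in this section are as $N\to\infty$, uniformly in $\phi$ and $L$.

\subsubsection*{Rods}
Divide $\La$ into \emph{boards} of dimensions $\ell\times\ell\times w\times\dots\times w$. In the coordinates of a board, \emph{row} $i$ is the set of cells with $(i-1)w<x_1\leq iw$, and \emph{column} $j$ is the set of cells with $(j-1)w<x_2\leq jw$.

A \emph{rod} is either a row in layer 0, or a column in one of the layers $1,2,3$. Each pair (cell, layer) belongs to exactly one rod, and every rod is a box whose sides are at least $w$. A \emph{bond} joins two adjacent cells of the same rod. Row $i$ will store variable $i$, and column $j$ in layer $k$ will store the $k$th variable of clause $j$.

\subsubsection*{Gates}
The \emph{patch} $(i,j)$ of a board consists of the $w^{d-1}$ cells in row $i$ and column $j$ with $x_1-(i-1)w=x_2-(j-1)w$. If variable $i$ occurs in clause $j$, the cells of this patch are called \emph{gates}. The set $\cG$ of all gates has size
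\[
|\cG|=3V/\ell.
\]

\subsubsection*{The two programs}
Let $g(x,k)$ be independent uniform signs, independent of the clusters and stray points. For a spin configuration $\tau$, write $\sigma=g\tau$. The program $R_0(g)$ requires that $\sigma$ take equal values at the two ends of every bond. The program $R_\phi(g)$ makes two more requirements.
\begin{itemize}
\item If variable $i$ is the $k$th variable of clause $j$, then $\sigma(x,0)=\sigma(x,k)$ at each gate $x$ of the patches $(i,j)$.
\item At the same gates, the values $\sigma(x,1),\sigma(x,2),\sigma(x,3)$ satisfy clause $j$.
\end{itemize}
Away from the gates, the rules depend on $g$ only through its products along bonds. So reversing $g$ on a large set changes the rules only at the boundary of that set and at gates.

For $b\in\{0,\phi\}$ put $H_b(g)=\tsp(P(R_b(g)))$.

\begin{theorem}\label{t.gap}
There are $\kappa>0$ and parameters $\mu,\delta,\e$, depending only on $d$, such that with probability $1-o(1)$,
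\begin{align*}
H_\phi(g)-H_0(g)&\leq\kappa|\cG|&&\text{if $\phi$ is satisfiable,}\\
H_\phi(g)-H_0(g)&\geq3\kappa|\cG|&&\text{if $\phi$ is far.}
\end{align*}
\end{theorem}

The proof compares $H_\phi(g)$ with $H_0(g\chi)$, or the reverse, for a sign function $\chi$ read off from an optimal tour. So we first need to control $H_b(g\chi)-H_b(g)$ for many functions $\chi$ simultaneously.

\begin{lemma}\label{l.incr}
Assume \eqref{e.noise}. Let $\chi,\chi'$ be fixed sign functions that differ at no more than $s$ pairs $(x,k)$. Then for $b\in\{0,\phi\}$ and $0<u\leq s$,
\[
\Pr\bigl(|H_b(g\chi)-H_b(g\chi')|\geq u\bigr)\leq2e^{-cu^2/s}.
\]
\end{lemma}
\begin{proof}
Let $Y$ be the difference, and let $I$ be the set where $\chi\neq\chi'$. Condition on the clusters, the stray points, and $g$ outside $I$. Then $g\chi$ and $g\chi'$ have the same distribution, so $Y$ has conditional mean zero.

Reversing $g$ at $v=(x,k)$ changes only rules within distance 1 of $x$. By Observation \ref{o.move}, it changes $Y$ by at most
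\[
z_v=C\sum_{|y-x|_\infty\leq1}(1+\xi_y).
\]
Revealing the signs in $I$ one at a time gives $\E e^{\lambda Y}\leq\E\prod_{v\in I}\cosh(\lambda z_v)$. We can split $I$ into $q\leq C$ classes, within each of which the $z_v$ are independent. By \eqref{e.noise}, $\E\cosh^q(\lambda z_v)\leq1+C\lambda^2$ for $|\lambda|\leq c$. H\"older's inequality now gives $\E e^{\lambda Y}\leq e^{C\lambda^2s}$ for such $\lambda$. Apply Markov's inequality with $\lambda=\pm c'u/s$, for a small constant $c'$.
\end{proof}

For $r\leq w$ a power of 2, divide each rod into cubes of side $r$ in the natural way. Let $\chi^{(r)}$ be the function that takes, on each cube, the majority value of $\chi$ there, with ties resolved as $+1$. A \emph{walk} will mean a sequence of successively adjacent cells starting at $(1,\dots,1)$.

\begin{lemma}\label{l.chain}
Given $C_1\geq1$ and $\eta>0$, there are a power of two $r_0$ and parameters $\mu,\delta,\e$ such that the following holds with probability $1-o(1)$. For every integer $m\geq|\cG|$ and every walk $\Gamma$ of length at most $C_1r_0^dm$:
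\begin{enumerate}[(a)]
\item the sum of $\xi_x$ over the cells visited by $\Gamma$ is at most $\eta m$;
\item if $\chi$ changes sign across at most $C_1m$ bonds, all with their ends on $\Gamma$, then
\[
|H_b(g\chi^{(r_0)})-H_b(g)|\leq\eta m\qquad\text{for }b\in\{0,\phi\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Here constants may depend on $C_1$, but not on $r_0$. We prove (b) first, using \eqref{e.noise} only for $t=1$. Note that $m\geq|\cG|\geq w^{d-1}$.

Fix $m$, and let $r_0\leq r<w$. Suppose that $\chi^{(r)}\neq\chi^{(2r)}$ somewhere in a cube of side $2r$. Then $\chi$ takes each sign on at least $r^d/2$ cells of that cube. By the edge-isoperimetric inequality for the grid \cite{BL}, it changes sign across at least $cr^{d-1}$ bonds of the cube. Hence there are at most $j=\lceil Cmr^{1-d}\rceil$ such cubes, and $\Gamma$ visits each of them.

To specify the set where $\chi^{(r)}\neq\chi^{(2r)}$, list a cell of $\Gamma$ in each of these cubes, in the order of the walk, together with a layer and a set of subcubes. The successive displacements form $j$ integer vectors (padded with zeros if necessary) of total $\ell_1$ norm at most $k=\lceil C_1r_0^dm\rceil$. Since $k/j\leq Cr^{2d}$, the number of possible lists, over all $\Gamma$ and $\chi$, is at most
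\[
C^j\binom{k+dj}{dj}\leq\exp\bigl(Cmr^{1-d}\log r\bigr)\leq\exp\bigl(Cmr^{-15/8}\bigr).
\]
The last step uses $d\geq3$.

At the top scale, we have $V\leq m\ell=mNw$ and $N\leq w^{1/8}$. So the number of possibilities for $\chi^{(w)}$ is at most
\[
2^{4V/w^d}\leq\exp\bigl(Cmw^{-15/8}\bigr).
\]
Put $\chi^{(2w)}\equiv1$. Multiplying these bounds over the scales from $r$ to $w$, we find that for each $r_0\leq r\leq w$ there are at most $\exp(Cmr^{-15/8})$ possible pairs $(\chi^{(r)},\chi^{(2r)})$. The two members of a pair differ at no more than $s=Cmr^{9/8}$ places. For $r<w$ this is because $j(2r)^d\leq Cmr$, and for $r=w$ it is because $V\leq mw^{9/8}$.

Apply Lemma \ref{l.incr} with $u=mr^{-1/4}$. The probability that some possible pair has
\[
|H_b(g\chi^{(r)})-H_b(g\chi^{(2r)})|\geq mr^{-1/4}
\]
is at most $2\exp(Cmr^{-15/8}-cmr^{-13/8})$. If $r_0$ is large enough, this is at most $2\exp(-\frac c2mr^{-13/8})$. As $r\leq w\leq\sqrt m$, we have $mr^{-13/8}\geq m^{3/16}$. The sum of these probabilities over $r$ and over $m\geq|\cG|$ is therefore $o(1)$. When none of these events occurs, summing over the scales gives
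\[
|H_b(g\chi^{(r_0)})-H_b(g)|\leq Cmr_0^{-1/4}.
\]
We fix $r_0$ so large that this is at most $\eta m$.

For (a), there are at most $(2d)^{k+1}$ walks of length at most $k$. By \eqref{e.noise}, each violates (a) with probability at most $2^{k+1}e^{-t\eta m}$. Choose $t$ so large that the product of these two quantities is at most $e^{-m}$, and then choose $\mu,\delta,\e$ accordingly.
\end{proof}

\subsection*{Proof of Theorem \ref{t.gap}}
We shall apply Lemma \ref{l.chain} with constants $C_1$ and $\eta$, depending only on $d$, that are specified below. Assume that its conclusions hold.

We treat the two cases together. If $\phi$ is far, put $(a,b)=(\phi,0)$, and let $\alpha$ be the constant function $+1$. If $\phi$ is satisfiable, put $(a,b)=(0,\phi)$, and let $\alpha$ give each rod the value of its variable in a fixed satisfying assignment. In both cases $\alpha$ is constant on rods and meets all the requirements that $R_b$ places on $\sigma$.

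Let $T$ be an optimal tour of $P(R_a(g))$, and let $B$ be its set of dirty cells. Extend its spins $\tau$ arbitrarily to $B$, and put $\sigma=g\tau$. Call a bond \emph{broken} if $\sigma$ changes sign across it. By \eqref{e.obey}, a rule can fail only within distance 1 of $B$. In particular every broken bond has an end within distance 1 of $B$.

\subsubsection*{The region to be repaired}
Let $U$ be the set of cells within distance $r_0+5$ of $B\cup\cG$. Divide $U$ into \emph{pieces}, by joining cells at distance at most 5. A piece is \emph{large} if its diameter is at least $w/2$, and \emph{small} otherwise. Let $K$ be the union of the large pieces, and put
\[
\Delta=|B\cap K|,\qquad m=\Delta+|\cG|.
\]
Patches have diameter $w-1$, so $\cG\subseteq K$. All marginal cells of $K$ are clean, and every cell within distance $r_0+2$ of $(B\cap K)\cup\cG$ is deep. Also $|\cG|\leq|K|\leq Cr_0^dm$.

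There are at most $C|K|/w$ large pieces. By Observation \ref{o.basic}(b) and the bound $V\leq\ell|K|$, one walk can visit all of them in
\[
CV^{1/d}(|K|/w)^{1-1/d}\leq C|K|\,(\ell/w^{d-1})^{1/d}\leq C|K|
\]
steps. Exploring each piece along a spanning tree, we obtain a walk $\Gamma$ that covers $K^+$ and has length at most $C_1r_0^dm$. Here $C_1$ depends only on $d$. We take it large enough that $K$ also contains at most $C_1\Delta$ broken bonds.

\subsubsection*{Removing the small pieces}
Each unit square of a rod contains an even number of broken bonds, and these all lie in one piece. The unit squares generate the cycle space of a box. So the broken bonds of a given piece form, in each rod, the edge boundary of some set of cells.

For a small piece, we can take this set inside the bounding box of the piece, because the rest of the rod is connected. The set then contains no gate. Indeed, the cells of the rod within distance 1 of a patch of gates form a connected subset of $K$. This subset contains no broken bond of the small piece, and it is too large to fit in the bounding box.

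Reverse the sign of $\sigma$ on each of these sets in turn, for all small pieces and all rods, and call the result $\tilde\sigma$. Then:
\begin{enumerate}[(i)]
\item $\tilde\sigma$ changes sign across exactly the broken bonds in $K$;
\item $\sigma\tilde\sigma$ does not change sign across any bond with an end in $K$;
\item $\tilde\sigma=\sigma$ at the gates.
\end{enumerate}

\subsubsection*{The comparison}
Define
\[
\chi=\alpha\tilde\sigma,\qquad g'=g\chi^{(r_0)},\qquad\tau'=\tau\chi\chi^{(r_0)}.
\]
By (i), $\chi$ and $\chi^{(r_0)}$ differ only in cubes of side $r_0$ that contain a broken bond of $K$. Hence $\tau'=\tau$ except at deep cells. The rules of $R_b(g')$ and $R_a(g)$ differ only at gates and at the ends of bonds across which $\chi^{(r_0)}$ changes sign. Such a bond is either broken in $K$ or has an end in one of the cubes just mentioned. So these cells are deep as well.

Finally, $g'\tau'=\alpha\sigma\tilde\sigma$. By (ii) and (iii), the spins $\tau'$ obey the rules of $R_b(g')$ throughout $K$. Lemma \ref{l.repair} and Lemma \ref{l.chain}(a) give
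\[
H_b(g')\leq H_a(g)-c_1\Delta+C\eta m.
\]
By (i), Lemma \ref{l.chain}(b) applies to $\chi$, so $H_b(g)\leq H_b(g')+\eta m$. Thus $H_b(g)-H_a(g)\leq-c_1\Delta+C_2\eta m$, where $C_2$ depends only on $d$. If $C_2\eta\leq c_1/2$, it follows that
\begin{equation}\label{e.compare}
H_b(g)-H_a(g)\leq-\tfrac12c_1\Delta+C_2\eta|\cG|.
\end{equation}

\subsubsection*{A far formula forces many dirty cells}
Suppose that $\phi$ is far, so that $a=\phi$. Fix a board, an offset $o\in\{1,\dots,w\}$, and values of $x_3,\dots,x_d$. These choices select one line of cells in each rod of the board: the line $x_1=(i-1)w+o$ in row $i$, and the line $x_2=(j-1)w+o$ in column $j$. The lines in row $i$ and column $j$ cross at a cell of the patch $(i,j)$.

Call a line \emph{intact} if $\tilde\sigma$ is constant on it. Give variable $i$ the value of $\tilde\sigma$ on the line in row $i$ if that line is intact, and an arbitrary value otherwise. By (iii), this assignment satisfies clause $j$ whenever the six lines belonging to that clause are intact and $\tau$ obeys the rules at the three gates where they cross.

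Each line and each gate belongs to at most five clauses. So the selected lines contain at least $\theta N/5$ \emph{witnesses}, each of which is either a broken bond in $K$ or a gate whose rule fails. There are $|\cG|/(3N)$ ways to make the selection, and different selections have different witnesses. Every witness is within distance 1 of $B\cap K$, and each cell is within distance 1 of at most $C$ witnesses. Therefore
\[
\Delta\geq c_2|\cG|
\]
for some $0<c_2\leq1$ depending only on $d$.

Put $\kappa=c_1c_2/8$ and $\eta=\kappa/C_2$. If $\phi$ is satisfiable, \eqref{e.compare} gives $H_\phi(g)-H_0(g)\leq\kappa|\cG|$. If $\phi$ is far, it gives $H_0(g)-H_\phi(g)\leq-4\kappa|\cG|+\kappa|\cG|$.\qed

\section{Efficient algorithms}\label{s.alg}
Fix the parameters of Theorem \ref{t.gap}, and the resulting value of $M$. All boxes in this section have rational corners. Let $Q\subseteq[0,1]^d$ be a cube, and let $S_0$ be a finite union of boxes outside $Q$. Write $\cF(Q,S_0)\subseteq\cF_M$ for the family of densities proportional to
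\[
1+(M-1)\mathbf 1_{S_0\cup S'},
\]
where $S'$ ranges over the finite unions of boxes in $Q$. We prove Theorem \ref{t.class} in the stronger form in which $\cF_M$ is replaced by any one of these families. Implied constants may now depend on $Q$, $S_0$ and $p$.

\subsection*{Proof of Theorem \ref{t.class}}
Suppose that an algorithm is $(\gamma,p)$-accurate on $\cF(Q,S_0)$. We are given $\phi$ and a value of $L$ as in Section \ref{s.gap}. Choose $g$ at random. Rescale and translate the unit cube so that $Q$ becomes $[0,DL]^d$; the whole cube then has volume $\Theta(V)$.

For $b\in\{0,\phi\}$, let $P_b$ be the union of $P(R_b(g))$ with an independent Poisson process outside $Q$, of intensity $\e M$ on $S_0$ and $\e$ elsewhere. With probability $1-o(1)$, $P_b$ has $n=\Theta(V)$ points. Given $g$ and $n$, these are independent points from a rescaled density in $\cF(Q,S_0)$. We can sample $P_b$ with negligible error in time polynomial in $V$, generating further digits as the algorithm asks for them.

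Use the same points outside $Q$ for both values of $b$. By Observation \ref{o.basic}(c), with probability $1-o(1)$,
\[
\tsp(P_\phi)-\tsp(P_0)=H_\phi(g)-H_0(g)+O\bigl(VL^{-1/(d-1)}\bigr).
\]
The error term is $o(|\cG|)$, since $L\geq\ell^d$ and $|\cG|=3V/\ell$.

Put $y_b=\E(\tsp(P_b)\mid g)$. By Observation \ref{o.basic}(d), the conditional standard deviation of $\tsp(P_b)$ is $O(\sqrt V)=o(|\cG|)$. So Theorem \ref{t.gap} shows that, with probability $1-o(1)$ over $g$,
\[
y_\phi-y_0\leq(\kappa+o(1))|\cG|\qquad\text{or}\qquad y_\phi-y_0\geq(3\kappa-o(1))|\cG|,
\]
according as $\phi$ is satisfiable or far.

Keeping $g$ fixed, run the algorithm on $\lceil10/p\rceil$ independent samples of each $P_b$. Let $z_b$ be the least length of a tour returned for $P_b$. With probability at least $0.9-o(1)$, all the samples have optimal lengths within $o(|\cG|)$ of the respective $y_b$, and the algorithm succeeds at least once for each $b$. We also have $\tsp(P_b)=O(V)$ by Observation \ref{o.basic}(b). Hence $z_b=y_b+o(|\cG|)$, provided that
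\begin{equation}\label{e.need}
\gamma(n)=o(1/\ell).
\end{equation}
In that case, comparing $z_\phi-z_0$ with $2\kappa|\cG|$ decides whether $\phi$ is satisfiable or far, with probability at least $0.9-o(1)$.

It remains to choose $L$. Start from an instance of 3SAT on $h$ variables. After the reduction of Section \ref{s.gap}, and padding if necessary, we have $h\leq N$ and $\ell\leq h^A$ for an absolute constant $A$.

For (a), take $L=\ell^k$, where $k\geq d$ is an integer with $adk>1$. Then \eqref{e.need} holds and the procedure takes polynomial time, so $\mathrm{NP}\subseteq\mathrm{BPP}$.

For (b), put $C_0=2Ad^2$. If $\gamma(n)=(\log n)^{-C_0}$, take $L=\ell\,2^{\lceil\sqrt h\rceil}$. Then $\gamma(n)=O(h^{-C_0/2})$, so \eqref{e.need} holds, and a polynomial time algorithm takes time $2^{O(\sqrt h)}$. If $\gamma=0$, take $L=\ell^d$. Then $n=O(h^{Ad^2})$, and $\exp(n^{1/C_0})=2^{O(\sqrt h)}$.\qed

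\subsection*{Proof of Theorem \ref{t.fixed}}
Consider the pairs (algorithm, error bound $\gamma$) that occur in those parts of the theorem whose hypotheses are true. We may take $a$ rational, so there are countably many pairs. List them so that each occurs infinitely often.

We choose disjoint cubes $Q_1,Q_2,\dots$ of total volume less than $\alpha$, sets $S_k\subseteq Q_k$, and integers $n_1<n_2<\cdots$. At stage $k$, pick $Q_k$, leaving room for later cubes. By the stronger form of Theorem \ref{t.class} just proved, the $k$th algorithm is not $(\gamma,1/k)$-accurate on $\cF(Q_k,S_1\cup\dots\cup S_{k-1})$. So there are $n_k>n_{k-1}$ and a finite union of boxes $S_k\subseteq Q_k$ such that it succeeds with probability less than $1/k$ on $n_k$ points from the density
\[
f_k\propto1+(M-1)\mathbf 1_{S_1\cup\dots\cup S_k}.
\]
We then require the later cubes to have total volume at most $1/(kMn_k)$.

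Let $S=\bigcup_kS_k$. Samples of size $n_k$ from $f$ and from $f_k$ are within total variation distance $1/k$. So the $k$th algorithm succeeds on $n_k$ points from $f$ with probability less than $2/k$.\qed

\section{Final Remarks}
Our densities oscillate on the scale of the distance between neighboring points, and the sample is hard because it reveals the pattern of these oscillations. The main problem left open is whether hardness can arise with no such pattern.

\begin{q}
Is the TSP hard on uniform points? As a first step, does Theorem \ref{t.class} hold for every $M>1$?
\end{q}

The restriction $d\geq3$ is more than a matter of routing wires. In Lemma \ref{l.chain}, the contribution of scale $r$ is about $mr^{(2-d)/2}$, up to logarithms, and for $d=2$ this does not decay. In the plane, an arbitrarily weak random field destroys the kind of order that our rods rely on \cite{AW}.

\begin{q}
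Is the planar TSP hard on $\cF_M$ for some constant $M$? Or does bounded noise make the plane easier than higher dimensions?
\end{q}

Finally, we have made no attempt to optimize $C_0$.

\begin{q}
Does finding an optimal tour for densities in $\cF_M$ require time $\exp(n^{1-1/d-o(1)})$, as it does in the worst case under the ETH \cite{BBKK}?
\end{q}

\end{document}
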